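\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Tt}{\widetilde{T}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ba}{\backslash}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the algebraicity of automorphic forms of half-integral weight for non-Hermitian groups}
\author{Claude}
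\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\textbf{1.} Let $G$ be a simply connected semisimple group over $\Q$, and let $\pi_\infty\otimes\pi_f$ be a cuspidal representation of $G(\A)$. If $\pi_\infty$ is in the discrete series, the Hecke eigenvalues of $\pi_f$ lie in a number field. The reason is that $\pi_f$ occurs in the cohomology of a local system attached to a finite-dimensional representation of $G$; see \cite{Cl}, \cite{Ja}. If $G$ is Hermitian, one can also use the coherent cohomology of a Shimura variety, which keeps track of $\pi_\infty$ under Galois conjugation \cite{BHR}.

\vspace{2mm}

\noindent\textbf{2.} Now replace $G(\A)$ by its metaplectic double cover $\Gt(\A)$. The genuine automorphic representations whose Archimedean component $D$ is in the discrete series generalise the modular forms of half-integral weight. Are their Hecke eigenvalues algebraic, and are their Galois conjugates automorphic?

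When the cover splits at infinity, local systems can still be used (Hill and Loeffler \cite{HL}). For holomorphic forms on symplectic groups, the theory is due to Shimura \cite{Sh1}, \cite{Sh2}. In general neither method applies. A non-split cover $\Gt_\infty$ has no genuine finite-dimensional representation, so there is no local system; and if $G$ is not Hermitian, there is no Shimura variety. This is the situation for the modular forms of half-integral weight on exceptional groups introduced by Leslie and Pollack \cite{LP}. We know of no earlier general result of algebraicity in it.

We answer both questions, for every $G$ having a discrete series, under a mild condition. We say that $D$ is \textit{strongly regular} if its Harish-Chandra parameter $\Lambda$ satisfies $\langle\Lambda,\alpha^\vee\rangle>1$ for the non-compact simple roots $\alpha$. For the usual cover of a group which is simply laced or of type $G_2$, these numbers lie in $\frac12+\Z$, so only the value $\frac12$ is excluded.

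\vspace{2mm}

\noindent\textbf{3.} The result is sharpest when $G$ has trivial centre. Its simple factors are then of type $G_2$, $F_4$ or $E_8$, the three types with no Hermitian form. Let $F_0$ be the smallest Galois extension of $\Q$ over which $G$ is an inner form of a split group, and write $m$ for the multiplicity in the discrete spectrum.

\vspace{2mm}

\noindent\textbf{Theorem 4.1.} \textit{Assume that $G$ has trivial centre and that $D$ is strongly regular. For every $\pi_f$ and every $\sigma\in\Aut(\C/F_0)$,}
$$
m(D\otimes\sigma(\pi_f))=m(D\otimes\pi_f).
$$
\textit{If this multiplicity is not zero, the field of rationality of $\pi_f$ is a number field. It is totally real or CM when $F_0=\Q$.}

\vspace{2mm}

For instance, on the quaternionic cusp forms for $G_2/\Q$ of any level and any half-integral weight $k\ge 5/2$, the Hecke operators have rational characteristic polynomials.

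\vspace{2mm}

\noindent\textbf{4.} When $G$ has a centre, the adjoint group must be taken into account. Already for $\SL(2)$, the component at a good prime $p$ of a unary theta series has field of rationality $\Q(\sqrt{\pm p})$. We call \textit{packet} of $\pi_p$ the finite set of its conjugates under $G_{\ad}(\Q_p)$.

\vspace{2mm}

\noindent\textbf{Theorem 4.2.} \textit{Let $G$ be arbitrary, $D$ strongly regular, and $m(D\otimes\pi_f)>0$. The Hecke eigenvalues of $\pi_f$ are algebraic, and the characters of the packets of all the $\pi_p$ are rational over a single number field. For $\sigma\in\Aut(\C/F_0)$ there is $\pi'_f$, with $m(D\otimes\pi'_f)>0$, such that $\pi'_p$ is in the packet of $\sigma(\pi_p)$ for every $p$.}

\vspace{2mm}

We also show that the eigenvalues are integral at the good primes where $G$ splits (Theorem 4.3).

\vspace{2mm}

\noindent\textbf{5.} We summarise the proof of Theorem 4.1. The multiplicity of $D$ is the index of a Dirac operator (Chapter~1). In Chapter~2 we compute the trace, on this index, of a Hecke operator having regular support at one prime $\ell$. It is a finite sum, with rational coefficients, of values of the character of $D$ at elements $\gamma\in G(\Q)$. These values are rational expressions in square roots of the eigenvalues of $\gamma$.

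To follow the action of $\sigma$ on this sum term by term, one would have to compare the signs of these square roots with the splitting of the cover over $G(\Q)$. We avoid this. Take $\ell$ split for $G$, and at $\ell$ take a contracting operator, of the type $U_\ell$. Then $\gamma$ lies in a split torus of $G(\Q_\ell)$, and the cover forces its orbital integral to vanish unless $\gamma$ is a square there. Each term is therefore \textit{totally $\ell$-adic}: all its conjugates lie in $\Q_\ell$. The contracting operators suffice to detect the spherical representations (Chapter~3). So the trace of a fixed Hecke operator is totally $\ell$-adic for almost all $\ell$ split in $F_0$. By Chebotarev's theorem it lies in $F_0$.

For linear groups, the trace formula of Chapter~2 is a consequence of Arthur's work; cf.~\cite{A6}. The invariant trace formula has been extended to covers by Li \cite{Li}, assuming a Paley--Wiener theorem at the real places. We give a direct proof of what we need, which does not use that assumption. Its main input is Arthur's evaluation of the weighted orbital integrals of matrix coefficients \cite{A1}. The test functions at infinity are those of Barbasch--Moscovici \cite{BM} and Labesse \cite{La}. At $\ell$ we use Casselman's character formula \cite{Ca} and the Iwahori--Hecke algebras of covers, first described by Savin (see \cite{Sa}, \cite{GGK}).

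\vspace{2mm}

\noindent\textbf{Caveat.} If $D$ is not strongly regular (weight $3/2$ for $G_2$), we prove Theorem 4.1 only for an alternating sum of multiplicities. Our results concern Hecke eigenvalues and multiplicities; they say nothing about Fourier coefficients.

\section{Double covers and their discrete series}

\subsection{}
Let $G$ be connected, semisimple and simply connected over $\Q$. We write $X$, $Y$, $Y_{\ad}$ for the weight, coroot and coweight lattices, and $W$ for the Weyl group. Fix a quadratic form $q:Y\to\Z$ invariant under $W$ and under the Galois group. (The usual metaplectic cover corresponds to $q=1$ on the short coroots. Groups over totally real fields are included, by restriction of scalars.)

Brylinski and Deligne \cite[\S\S~4, 10]{BD} attach to $q$ a central extension of $G$ by $K_2$, and thus double covers $\Gt_v$, $\Gt_f$, $\Gt(\A)$ of $G(\Q_v)$, $G(\A_f)$, $G(\A)$. The last one is split over $G(\Q)$, which we view as a subgroup. The group $G_{\ad}(\Q_v)$ acts on $\Gt_v$, extending conjugation, and $G_{\ad}(\Q)$ preserves the subgroup $G(\Q)$.

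For $y\in Y_{\ad}$ define $B_y\in X$ by $\langle B_y,\alpha^\vee\rangle=q(\alpha^\vee)\langle\alpha,y\rangle$. If $T$ is a split maximal torus over $\Q_\ell$ and $u\in\Q_\ell^\times$, the element $y(u)\in T_{\ad}(\Q_\ell)$ acts on the inverse image $\Tt$ of $T(\Q_\ell)$ by
\begin{equation}\label{hilb}
t\longmapsto (u,B_y(t))_\ell\; t,
\end{equation}
where $(\ ,\ )_\ell$ is the Hilbert symbol \cite[4.13]{BD}. We set
$$
X^\natural=\{\chi\in X:\ \langle\chi,\alpha^\vee\rangle \text{ is even whenever } q(\alpha^\vee) \text{ is even}\}.
$$
This lattice is stable under $W$. Taking for $y$ the fundamental coweights, we see that
\begin{equation}\label{Xnat}
X^\natural=\{B_y: y\in Y_{\ad}\}+2X .
\end{equation}

All representations and functions on the covers will be \textit{genuine}, i.e.\ odd under the non-trivial element of the kernel. A \textit{level} is a compact open subgroup $K=\prod K_p$ of $G(\A_f)$, lifted to $\Gt_f$. At the finite places, Haar measures give rational volumes to compact open subgroups. Thus for $\sigma\in\Aut(\C)$, $\pi_f$ admissible and $h\in C_c^\infty(\Gt_f)$ with values in $\Q$,
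$$
\tr\sigma(\pi_f)(h)=\sigma(\tr\pi_f(h)).
$$

\subsection{}
From now on we assume that $G(\R)$ has a compact Cartan subgroup, and that $\Gt_\infty$ is not split. It is then a connected semisimple Lie group with finite centre. Let $K_\infty\subset\Gt_\infty$ be maximal compact.

Fix a genuine discrete series representation $D$, with Harish-Chandra parameter $\Lambda$. We order the roots so that $\Lambda$ is dominant, and write $\rho=\rho_c+\rho_n$ as usual. Let $S^\pm$ be the half-spin modules, $\rho_n$ being a weight of $S^+$, and set
$$
\tau^\pm=V_{\Lambda-\rho_c}\otimes S^\pm,\qquad \tau=\tau^+\oplus\tau^-,\qquad \Delta=|\Lambda|^2-|\rho|^2-\Omega .
$$
Here $V_\mu$ has highest weight $\mu$ and $\Omega$ is the Casimir operator; $\tau^\pm$ are genuine representations of $K_\infty$. For $\pi$ irreducible and unitary, let
$$
\ind(\pi)=\dim\Hom_{K_\infty}(\tau^+,\pi)-\dim\Hom_{K_\infty}(\tau^-,\pi).
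$$

By Parthasarathy's formula \cite{P1}, $\Delta$ is the square of the Dirac operator on $\Hom_{K_\infty}(\tau,\pi)$. So $\Delta(\pi)\ge0$ if this space is not zero. We call $\pi$ \textit{harmonic} if the space is not zero and $\Delta(\pi)=0$; otherwise $\ind(\pi)=0$. A harmonic representation has infinitesimal character $\Lambda$ (Huang and Pand\v zi\'c \cite{HP}). The only harmonic discrete series is $D$, and $\ind(D)=1$ \cite{P1}, \cite{AS}.

For an irreducible representation $\pi_f$ of $\Gt_f$, we define
$$
e(\pi_f)=\sum_{\pi_\infty} m(\pi_\infty\otimes\pi_f)\,\ind(\pi_\infty)\in\Z .
$$

\begin{definition}
$D$ is \emph{strongly regular} if $\langle\Lambda,\alpha^\vee\rangle>1$ for every non-compact simple root $\alpha$.
\end{definition}

\begin{lemma}\label{isol}
If $D$ is strongly regular, it is the only harmonic representation. Hence $e(\pi_f)=m(D\otimes\pi_f)$.
\end{lemma}

This is the classical vanishing argument of Parthasarathy. Put $\lambda=\Lambda-\rho$. For a compact simple root, $\langle\Lambda,\alpha^\vee\rangle$ is a positive integer. So $\lambda$ is dominant, and it is strictly positive on the positive non-compact roots.

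Let $\pi$ be harmonic, and $V_\mu$ a $K_\infty$-type common to $\pi$ and $\tau$. Then $\mu=\Lambda-\rho_c+\rho_n-\Sigma_n$, where $\Sigma_n$ is a sum of distinct positive non-compact roots. The Dirac inequality \cite{P2} states that $|v(\mu-\rho_n)+\rho_c|\ge|\Lambda|$, where $v$ is an element of the compact Weyl group making $\mu-\rho_n$ dominant. Write $v^{-1}\rho_c=\rho_c-\Sigma_c$. Then $\xi=\rho-\Sigma_n-\Sigma_c$ is a weight of the representation of highest weight $\rho$, so $|\xi|\le|\rho|$ and
$$
|\Lambda|^2\le|\lambda+\xi|^2\le|\Lambda|^2-2(\lambda,\Sigma_n).
$$
Thus $\Sigma_n=0$ and $\mu=\lambda+2\rho_n$. An irreducible unitary representation with infinitesimal character $\Lambda$ which contains this $K_\infty$-type is isomorphic to $D$ \cite[Prop.~6.1]{VZ}.

\subsection{}
We need to know which irrationalities occur in the character $\Theta_D$. Let $\gamma\in\Gt_\infty$ be regular semisimple. Let $T$ be the centraliser of its image in $G$, and choose positive roots for $T$.

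\begin{lemma}\label{char}
We have
$$
\Theta_D(\gamma)\prod_{\alpha>0}(1-\alpha(\gamma)^{-1})=\sum_j c_j\,x_j,\qquad x_j^2=\chi_j(\gamma),
$$
a finite sum where $c_j\in\Q$ and $\chi_j\in X^\natural$ belong to finite sets depending only on $D$.
\end{lemma}

First, $2\Lambda\in X^\natural$. Indeed $\Lambda-\rho$ is a character of a double cover of the compact torus, so $2\Lambda\in X$. If $q(\alpha^\vee)$ is even, the cover splits over the rank one subgroup attached to $\alpha$, so $\langle\Lambda,\alpha^\vee\rangle\in\Z$.

After conjugation, write $\gamma=k\exp H$, with $k$ in the compact Cartan subgroup and $H$ a hyperbolic element commuting with $k$. Let $\mathfrak z$ be the centraliser of $k$ in the Lie algebra. We identify $T$ with the compact torus, over $\C$, by a conjugation fixing $k$. Harish-Chandra's construction \cite{HC} expresses $\Theta_D(k\exp H)$ by Fourier transforms of elliptic orbits in $\mathfrak z$. It gives for the left-hand side
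$$
\sum_{w\in W_{K_\infty}}\ \sum_{u\in W(\mathfrak z)} c(u,w,H)\; e^{w\Lambda-\rho}(k)\; e^{(uw\Lambda-\rho)(H)} .
$$
The coefficients $c(u,w,H)$ are, up to sign, the discrete series constants. They are integers, and depend only on root systems and chambers (cf.~\cite{GKM}). Since $u$ fixes the image of $k$ in $G$, the square of the product of the two exponentials is $\chi(\gamma)$, with $\chi=2uw\Lambda-2\rho\in X^\natural$.

\section{A trace formula}

\subsection{}
For $h\in C_c^\infty(\Gt_f)$ we set
$$
\mathcal T(h)=\sum_{\pi_f}e(\pi_f)\tr\pi_f(h).
$$
The sum is finite by Lemma \ref{gap} below.

Let $\gamma\in G(\Q)$ be regular semisimple. Its centraliser $T$ is a torus, since $G$ is simply connected. Let $A$ be the maximal $\Q$-split subtorus of $T$. We call $\gamma$ \textit{special} if $T(\R)/A(\R)$ is compact; then $T(\Q)$ is discrete and cocompact in $T(\A_f)$. Write $\gamma=\gamma_\infty\gamma_f$ in $\Gt(\A)$. We put
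$$
O(\gamma_f,h)=\int_{T(\A_f)\ba G(\A_f)}h(y^{-1}\gamma_f y)\,dy
$$
if $T(\A_f)$ centralises $\gamma_f$, and $O(\gamma_f,h)=0$ otherwise.

\begin{theorem}\label{TF}
Assume $h=h_\ell\otimes h^\ell$, with $h_\ell$ supported on regular semisimple elements. Then
\begin{equation}\label{tf}
\mathcal T(h)=\sum_\gamma(-1)^{\dim A}\,\vol(T(\Q)\ba T(\A_f))\ \Theta_D(\gamma_\infty^{-1})\ O(\gamma_f,h).
\end{equation}
The sum is over the special conjugacy classes in $G(\Q)$, and has finitely many non-zero terms.
\end{theorem}

We first check that only finitely many special classes meet the support of $h$ after conjugation by $G(\A_f)$. For such $\gamma$, the eigenvalues of $\gamma^{\pm1}$ in a faithful representation are bounded at every finite place, and are units outside a fixed finite set. We may assume that the centraliser $M$ of $A$ is a standard Levi subgroup. By the product formula, the rational characters of $M$ are bounded on $\gamma^{\pm1}$ at infinity. As $T(\R)/A(\R)$ is compact, so are all the eigenvalues. The $G(\A)$-class of $\gamma$ therefore meets a fixed compact set, and only finitely many semisimple $G(\Q)$-classes do so \cite[\S~9]{A4}.

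The proof of (\ref{tf}) occupies the rest of this chapter. We fix a level $K$ under which $h$ is bi-invariant, small enough to lie in the maximal compact subgroup used for reduction theory.

\subsection{}
Let $\mathcal H$ be the subspace of $L^2(G(\Q)\ba\Gt(\A))^K$ whose $K_\infty$-types occur in $\tau$. Let $\mathcal H_\infty$ be the analogous subspace of $L^2(\Gt_\infty)$.

\begin{lemma}\label{gap}
There is $c>0$ such that the spectrum of $\Delta$, on $\mathcal H$ and on $\mathcal H_\infty$, lies in $\{0\}\cup[c,\infty[$. Its kernel lies in the discrete spectrum, and is finite-dimensional on $\mathcal H$.
\end{lemma}

We use Langlands' spectral decomposition, proved for covers in \cite{MW}, and Harish-Chandra's Plancherel theorem. Each space is a sum of families of representations induced from unitary twists of discrete representations of Levi subgroups $M$. On each family $\Delta$ attains a minimum. The $K_\infty$-types and the level being fixed, only finitely many families, counted with multiplicity, have their minimum below a given bound (cf.~\cite{BG}).

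It remains to see that a representation unitarily induced from $M\ne G$ has no harmonic constituent. Otherwise the inducing representation would have a real, regular infinitesimal character $\Lambda'$. We view it on a Cartan subalgebra of $M$ stable under the Cartan involution $\theta$. Unitarity gives $\theta\Lambda'\in W_M\Lambda'$. Since $G(\R)$ has a compact Cartan subgroup, $\theta$ is inner and acts as an element of $W$. This element is not in $W_M$, as it acts by $-1$ on the split centre of $M$. This contradicts the regularity of $\Lambda'$.

\vspace{2mm}

Choose an even function $\varphi$ on $\R$, with $\varphi(0)=1$, whose Fourier transform is smooth and compactly supported. Let $t=2^j$, $j\ge 0$. Let $k_t^\pm:\Gt_\infty\to\mathrm{End}(\tau^\pm)$ be the convolution kernel of $\varphi(t\sqrt\Delta)$ on the homogeneous bundle defined by $\tau^\pm$. The difference of the traces of these kernels gives a function $f_t$, invariant under conjugation by $K_\infty$, such that
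\begin{equation}\label{ft}
\pi(f_t)=\varphi\big(t\sqrt{\Delta(\pi)}\big)\,\pi(\varepsilon)
\end{equation}
for $\pi$ irreducible and unitary. Here $\varepsilon$ is the complex conjugate of the character of $\tau^+-\tau^-$, seen as a measure on $K_\infty$.

\begin{lemma}\label{test}
(i) $f_t$ is smooth, and supported within distance $O(t)$ of $K_\infty$.

(ii) For every proper real parabolic subgroup $LN$, and every $l\in\widetilde L$, we have $\int_N f_t(ln)\,dn=0$.

(iii) As $t\to\infty$, $f_t$ converges in Harish-Chandra's Schwartz space to a $K_\infty$-finite matrix coefficient $f_D$ of the dual of $D$, with $\tr D(f_D)=1$.
\end{lemma}

Part (i) follows from ellipticity and the finite propagation speed of the wave equation.

Part (ii) is Labesse's observation \cite{La}. On $N$-invariant sections, $\Omega$ acts through the Casimir operator of $L$, with the usual shift. So the normalised constant term of $k_t^\pm$ is the kernel of a function of that operator, the same for both signs, on the bundle defined by the restriction of $\tau^\pm$ to $K_\infty\cap\widetilde L$. These two restrictions are isomorphic, by Clifford multiplication with a non-zero vector in the split centre of $L$. The two traces therefore cancel.

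For (iii), let $f_D$ be the component of $f_t$ along the discrete series $D$; it does not depend on $t$. By (\ref{ft}), Lemma \ref{gap} and the Plancherel formula,
$$
\|(1+\Delta)^k(f_t-f_D)\|_2=O(t^{-n})\qquad\text{for all } k,n .
$$
Our functions have fixed $K_\infty$-types on both sides, so the same bound holds for all their left and right derivatives. By (i), the bound for $f_{2t}-f_t$ and its derivatives survives multiplication by any power of the distance. These weighted $L^2$-norms define the topology of the Schwartz space \cite{Be}, and (iii) follows.

\subsection{}
Let $f=f_t\otimes h$. Fix a minimal parabolic $\Q$-subgroup, with modulus $\delta_0$ and height function $H_0$. For a sufficiently regular parameter $R$, let $F(x,R)$ be Arthur's characteristic function of a large compact subset of $G(\Q)\ba G(\A)$ \cite[\S~6]{A2}. We take $R=tR_0$, where $R_0$ is a large regular vector, and consider
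$$
J_t=\int_{G(\Q)\ba G(\A)}F(x,R)\sum_{\gamma\in G(\Q)}f(x^{-1}\gamma x)\,dx .
$$

\begin{proposition}\label{spec}
$J_t\to\mathcal T(h)$ as $t\to\infty$.
\end{proposition}

$J_t$ is the trace on $\mathcal H$ of $FU_tF$, where $U_t$ is convolution by $f$ and $F$ is multiplication by $F(\cdot,R)$. Write $U_t=U+U_t'$, according to the kernel of $\Delta$ and its orthogonal complement. The operator $U$ has finite rank, is independent of $t$, and has trace $\mathcal T(h)$. So $\tr(FUF)\to\mathcal T(h)$.

By (\ref{ft}) and Lemma \ref{gap}, $U'_t=(1+\Delta)^{-k}V_t(1+\Delta)^{-k}$ with $\|V_t\|=O(t^{-n})$, for any $k$ and $n$. Let $x$ be in a Siegel set. The translate by $x$ of a fixed neighbourhood of $1$ maps to the quotient with multiplicity $O(\delta_0(x))$. So Sobolev's inequality gives, for $k$ large,
$$
|u(x)|^2\ll\delta_0(x)\,\|(1+\Delta)^ku\|^2\qquad(u\in\mathcal H).
$$
The measure on the Siegel set contains the factor $\delta_0^{-1}$. Hence the square of the Hilbert--Schmidt norm of $F(1+\Delta)^{-k}$ is $O(t^r)$, where $r$ is the $\Q$-rank. Thus $\tr(FU'_tF)=O(t^{r-n})$, which proves the proposition.

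\subsection{}
We now compute $J_t$ by conjugacy classes. Only regular semisimple classes occur, because of $h_\ell$. Thus
\begin{equation}\label{geom}
J_t=\sum_\gamma\int_{T(\Q)\ba G(\A)}F(y,R)\,f(y^{-1}\gamma y)\,dy .
\end{equation}

Let $P=\delta^{-1}P_\alpha\delta$ be a maximal parabolic $\Q$-subgroup, where $P_\alpha$ is standard and $\delta\in G(\Q)$. We say that $P$ \textit{destabilises} $y$ if $\varpi_\alpha(H_0(\delta y)-R)>0$. We use three facts from reduction theory (\cite[\S\S~6--7]{A2}, \cite[\S~3.6]{LW}).
\begin{itemize}
\item[(a)] $F(y,R)=1$ if, and only if, no $P$ destabilises $y$.
\item[(b)] If $F(y,R)=0$, there is a destabilising $P=\delta^{-1}P_\alpha\delta$ such that $\delta y$ is in the Siegel set and $\alpha(H_0(\delta y))>\alpha(R)$.
\item[(c)] For this $P$, and $\gamma\in G(\Q)$ not in $P$, we have $\|y^{-1}\gamma y\|\gg e^{\epsilon\alpha(R)}$, with $\epsilon>0$ depending only on $G$.
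\end{itemize}
Let $w_\gamma(y)$ be $0$ if some $P$ containing $\gamma$ destabilises $y$, and $1$ otherwise. For $R_0$ large, Lemma \ref{test}(i) and (a)--(c) show that $F(y,R)=w_\gamma(y)$ whenever $f(y^{-1}\gamma y)\ne0$. We make this substitution in (\ref{geom}).

Choose $\gamma$ in its class so that the centraliser $M$ of $A$ is standard. The parabolic $\Q$-subgroups containing $\gamma$ are those containing $M$. In particular $w_\gamma$ is left invariant under $T(\A)^1$. The function $y\mapsto f(y^{-1}\gamma y)$ transforms under $T(\A)$ by the commutator with $\gamma$, a quadratic character. If it is not trivial, it is not trivial on $T(\A)^1$, and the integral vanishes. The corresponding term of (\ref{tf}) vanishes too, since either $\Theta_D(\gamma_\infty^{-1})$ or $O(\gamma_f,h)$ is zero. Otherwise, integrating first over $T(\Q)\ba T(\A)$, we obtain
\begin{equation}\label{woi}
\vol(T(\Q)\ba T(\A)^1)\int_{T(\A)\ba G(\A)}f(y^{-1}\gamma y)\,v_M(y,R)\,dy,
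\end{equation}
where $v_M(y,R)$ is Arthur's weight, the volume of a convex hull in $\mathfrak a_M$ \cite[\S~8]{A2}.

By the product formula for $(G,M)$-families \cite[Lemma 6.3]{A3},
$$
v_M(y,R)=\sum_{Q\supset M}v_M^Q(y_\infty)\,c_Q(y_f,R),\qquad c_G=1 .
$$
The orbital integral of $f_t$ with weight $v_M^Q$ is a weighted orbital integral of its constant term along $Q$. It vanishes for $Q\ne G$ by Lemma \ref{test}(ii). So the integral in (\ref{woi}) equals
$$
O(\gamma_f,h)\int_{T(\R)\ba G(\R)}f_t(y^{-1}\gamma_\infty y)\,v_M^G(y)\,dy .
$$

If $\gamma$ is not special, $T$ lies in a real Levi subgroup $M_1\subsetneq M$. The descent formula \cite[Prop.~7.1]{A5} writes $v_M^G$ as a linear combination of weights $v_{M_1}^Q$, with $Q$ proper. The integral vanishes, again by Lemma \ref{test}(ii).

There remain the special classes. By \S~2.1 they lie in a finite set which does not depend on $t$, so we may pass to the limit in each term. Arthur \cite[\S\S~7--9]{A1} shows that weighted orbital integrals are continuous on the Schwartz space and that, for $T(\R)/A(\R)$ compact,
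$$
\int_{A(\R)^0\ba G(\R)}f_D(y^{-1}\gamma_\infty y)\,v_M^G(y)\,dy=(-1)^{\dim A}\,\Theta_D(\gamma_\infty^{-1}).
$$
(The setting there is Harish-Chandra's class of groups, which contains $\Gt_\infty$.) Finally,
$$
\vol(T(\Q)\ba T(\A)^1)=\vol(A(\R)^0\ba T(\R))\ \vol(T(\Q)\ba T(\A_f)).
$$
With Lemma \ref{test}(iii) and Proposition \ref{spec}, this proves Theorem \ref{TF}.

\section{Split primes}

\subsection{}
In this chapter $\ell$ is an odd prime such that $G$ is split over $\Q_\ell$. Let $\Q^{(\ell)}\subset\overline\Q\subset\C$ be the field of \textit{totally $\ell$-adic} numbers, those whose image under every embedding $\overline\Q\to\overline\Q_\ell$ lies in $\Q_\ell$.

Fix a split model of $G$ over $\Z_\ell$, with Borel subgroup $T_0N_0$. The cover splits uniquely over $G(\Z_\ell)$; a representation is \textit{spherical} if it has a non-zero vector fixed by this group. Let $I$ be the pro-$\ell$ radical of the Iwahori subgroup, and $T_1=I\cap T_0(\Q_\ell)$.

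We say that $z\in\Tt_0$ is \textit{contracting} if $|\alpha(z)|_\ell<1$ for all $\alpha>0$. Let $h_z$ be the genuine function equal to $1$ on $IzI$ and supported on $\pm IzI$. It is well defined, since a pro-$\ell$ group has only one lifting. We recall two standard facts \cite{Ca}. The first concerns only $G(\Q_\ell)$. The second follows from the Iwahori factorisation of $I$ and Jacquet's lemma, which hold for covers.
\begin{itemize}
\item[(a)] Every element of $IzI$ is conjugate to an element of $zT_1$. In particular it is regular, and its centraliser is a split torus.
\item[(b)] For $\pi$ admissible, $\tr\pi(h_z)$ is the trace of $z$ on $(\pi_{N_0})^{T_1}$, up to a positive factor depending only on $z$. Here $\pi_{N_0}$ is the normalised Jacquet module.
\end{itemize}

Let $\Xi$ be a set of representatives for the finite cokernel of $G(\Q_\ell)\to G_{\ad}(\Q_\ell)$. We write $h^g$, $\pi^g$ for the conjugates by $g$, and set
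$$
\bar h_z=\sum_{g\in\Xi}h_z^g,\qquad \bar e(\pi_f)=\sum_{g\in\Xi}e(\pi_f^g).
$$
If $G$ has trivial centre, $\bar h_z=h_z$ and $\bar e=e$.

\begin{proposition}\label{tot}
If $h^\ell$ has rational values, $\mathcal T(\bar h_z\otimes h^\ell)\in\Q^{(\ell)}$.
\end{proposition}

We show that each term of (\ref{tf}) lies in $\Q^{(\ell)}$. The volume and the orbital integral are rational. Assume that the latter is not zero. By (a), $T$ is split over $\Q_\ell$.

The orbital integral of $\bar h_z$ is a genuine function of $\gamma_\ell$, invariant under $G_{\ad}(\Q_\ell)$. Since it does not vanish, no element of $T_{\ad}(\Q_\ell)$ sends $\gamma_\ell$ to $-\gamma_\ell$. By (\ref{hilb}), $B_y(\gamma)$ is a square in $\Q_\ell$ for every $y\in Y_{\ad}$. By (\ref{Xnat}), so is $\chi(\gamma)$ for every $\chi\in X^\natural$.

Now any embedding $\overline\Q\to\overline\Q_\ell$ identifies the characters of $T$ over $\overline\Q$ with those of the split torus $T_{\Q_\ell}$, and respects $X^\natural$. It therefore sends into $\Q_\ell$ the numbers $\alpha(\gamma)$ and $\pm\sqrt{\chi(\gamma)}$, $\chi\in X^\natural$. By Lemma \ref{char} it sends $\Theta_D(\gamma_\infty^{-1})$ into $\Q_\ell$.

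\subsection{}
The functions $h_z$ do not separate the irreducible representations of $\Gt_\ell$. We show that they do detect the spherical ones, up to $G_{\ad}(\Q_\ell)$.

\begin{lemma}\label{socle}
Let $\pi$ be irreducible and spherical. There is an irreducible representation $\eta$ of $\Tt_0$, trivial on $T_1$, which occurs in $\pi_{N_0}$, and such that every irreducible $\pi'$ whose Jacquet module contains $\eta$ is conjugate to $\pi$ under $G_{\ad}(\Q_\ell)$.
\end{lemma}

We enlarge the group. Let $G^\sharp=G\rtimes T_{0,\ad}$, a split reductive group with maximal torus $T^\sharp=T_0\times T_{0,\ad}$. Since $T_{0,\ad}$ acts on the extension of $G$ by $K_2$, the group $\Gt^\sharp=\Gt_\ell\rtimes T_{0,\ad}(\Q_\ell)$ is a Brylinski--Deligne cover of $G^\sharp(\Q_\ell)$. It is split over $G^\sharp(\Z_\ell)$. The product of $\Gt_\ell$ with the centre of $\Gt^\sharp$ is a normal subgroup of finite index, so Clifford theory applies.

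Put $n_\alpha=2$ if $q(\alpha^\vee)$ is odd, and $n_\alpha=1$ otherwise. Let $Y^\sharp$ be the lattice of cocharacters of $T^\sharp$ whose values lift to the centre of $\Tt^\sharp$. The genuine Iwahori--Hecke algebra of $\Gt^\sharp$ is the affine Hecke algebra, with equal parameters $\ell$, attached to $Y^\sharp$, the coroots $n_\alpha\alpha^\vee$ and the roots $\alpha/n_\alpha$. Its finite part consists of the functions supported over $G^\sharp(\Z_\ell)$. See \cite{GGK}, and \cite{Sa} for earlier cases.

By (\ref{hilb}), $Y^\sharp$ contains the cocharacters $n_{\alpha_i}\varpi_i^\vee$ of $T_{0,\ad}$. They are dual to the simple roots $\alpha_i/n_{\alpha_i}$. By Steinberg's theorem \cite{St}, the stabiliser in $W$ of any character of $Y^\sharp$ is then generated by the reflections in the coroots on which that character is trivial. Under this condition Kato's theorem \cite{Ka} states that a principal series module with dominant real part is generated by its spherical vector. Dually:

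\vspace{2mm}

$(*)$ \textit{If $\eta^\sharp$ is an irreducible unramified representation of $\Tt^\sharp$ with antidominant real part, $\Ind(\eta^\sharp)$ has a unique irreducible submodule, which is its spherical constituent.}

\vspace{2mm}

Choose an irreducible representation $\pi^\sharp$ of $\Gt^\sharp$ whose restriction contains $\pi$. The group $T_{0,\ad}(\Z_\ell)$ has an eigenvector among its $G(\Z_\ell)$-fixed vectors. After twisting by a character of $T_{0,\ad}(\Q_\ell)$, we may assume that $\pi^\sharp$ is spherical. By $(*)$ it is the socle of some $\Ind(\eta^\sharp)$. The restriction of $\Ind(\eta^\sharp)$ to $\Gt_\ell$ is the direct sum of the $\Ind(\eta)$, where $\eta$ runs over the irreducible summands of $\eta^\sharp|_{\Tt_0}$. These are trivial on $T_1$. Choose one such that $\pi\subset\Ind(\eta)$; it occurs in $\pi_{N_0}$.

Suppose $\eta$ occurs in $\pi'_{N_0}$. An irreducible genuine representation of $\Tt_0$ is determined by its central character, so $\eta$ is a quotient of $\pi'_{N_0}$. Thus $\pi'\subset\Ind(\eta)\subset\Ind(\eta^\sharp)$. The $\Gt^\sharp$-module generated by $\pi'$ is semisimple over $\Gt_\ell$, hence over $\Gt^\sharp$. By $(*)$ it is $\pi^\sharp$. So $\pi$ and $\pi'$ are conjugate under $T_{0,\ad}(\Q_\ell)$.

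\begin{lemma}\label{sep}
Let $a$ be a $G_{\ad}(\Q_\ell)$-invariant function on the irreducible representations of $\Gt_\ell$, non-zero on only finitely many of those having $I$-fixed vectors. If $\sum a(\pi)\tr\pi(h_z)=0$ for all contracting $z$, then $a(\pi)=0$ for all spherical $\pi$.
\end{lemma}

By (b), the character of the virtual representation $\sum a(\pi)(\pi_{N_0})^{T_1}$ of $\Tt_0$ vanishes on the contracting elements. Let $t\in\Tt_0$, and let $z$ be contracting; $z^2$ is central in $\Tt_0$. The value of the character at $tz^{2n}$ is a finite sum of exponentials in $n$. It vanishes for $n$ large, hence for $n=0$. So the virtual representation is zero.

For $\pi$ spherical, take $\eta$ as in Lemma \ref{socle}. Since $a$ is invariant, the multiplicity of $\eta$ in the virtual representation is $a(\pi)$ times a positive integer. Hence $a(\pi)=0$.

\subsection{}
We can now transport multiplicities by the automorphisms which fix $\Q^{(\ell)}$.

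\begin{proposition}\label{key}
If $\pi_\ell$ is spherical and $\sigma\in\Aut(\C/\Q^{(\ell)})$, then $\bar e(\sigma(\pi_f))=\bar e(\pi_f)$.
\end{proposition}

For $h^\ell$ with rational values,
$$
\mathcal T(\bar h_z\otimes h^\ell)=\sum_{\pi_f}\bar e(\pi_f)\,\tr\pi_\ell(h_z)\,\tr\pi^\ell(h^\ell).
$$
By Proposition \ref{tot} this number is fixed by $\sigma$. Put $a(\pi_f)=\bar e(\pi_f)-\bar e(\sigma^{-1}(\pi_f))$. Then
$$
\sum_{\pi_f}a(\pi_f)\,\tr\pi_\ell(h_z)\,\tr\pi^\ell(h^\ell)=0,
$$
and by linearity this holds for all $h^\ell$. For $h^\ell$ of a given level, the sum runs over a finite set independent of $z$. By the linear independence of characters we may fix $\pi^\ell$. The function $\pi_\ell\mapsto a(\pi_\ell\otimes\pi^\ell)$ then satisfies the hypotheses of Lemma \ref{sep}, and so vanishes on the spherical representations. As $\sigma$ permutes these, the proposition follows.

\section{Galois conjugation}

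\subsection{}
The group $G$ is split at almost all the primes which split completely in $F_0$. We will use the following consequence of Chebotarev's theorem:
\begin{equation}\label{cheb}
\textit{if $x\in\Q^{(\ell)}$ for almost all $\ell$ split in $F_0$, then $x\in F_0$.}
\end{equation}
Indeed, almost all the primes split in $F_0$ are then split in the Galois closure of $\Q(x)$, which is therefore contained in $F_0$.

\begin{theorem}\label{main1}
Assume that $G$ has trivial centre, and let $D$ be any genuine discrete series representation. Then $\mathcal T(h)\in F_0$ for all $h$ with rational values, and
$$
e(\sigma(\pi_f))=e(\pi_f)\qquad(\sigma\in\Aut(\C/F_0)).
$$
If $e(\pi_f)\neq0$, the field of rationality of $\pi_f$ is a number field, totally real or CM when $F_0=\Q$. If $D$ is strongly regular, this holds with $m(D\otimes\pi_f)$ in place of $e(\pi_f)$.
\end{theorem}

Let $h$ have rational values. For almost all $\ell$, only representations spherical at $\ell$ contribute to $\mathcal T(h)$. If moreover $\ell$ is odd and split, Proposition \ref{key} shows that $\mathcal T(h)$ is fixed by $\Aut(\C/\Q^{(\ell)})$, and so lies in $\Q^{(\ell)}$. By (\ref{cheb}), $\mathcal T(h)\in F_0$. The invariance of $e$ follows by the linear independence of characters.

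At a given level, only finitely many $\pi_f$ have $e(\pi_f)\ne0$. Each of them thus has a finite orbit under $\Aut(\C/F_0)$, and its field of rationality is a number field. If $F_0=\Q$, all the $\sigma(\pi_f)$ occur in the discrete spectrum, so they are unitary. The complex conjugate of $\sigma(\pi_f)$ is then $\sigma(\pi_f^\vee)$. So complex conjugation induces the same automorphism of the field of rationality in all its embeddings, and this field is totally real or CM. The last assertion is Lemma \ref{isol}.

\vspace{2mm}

We spell out the case considered in \cite{LP}. Let $G/\Q$ be of type $G_2$, $F_4$ or $E_8$, with $G(\R)$ quaternionic and with its usual cover. Let $\beta$ be the highest root, and $h^\vee=4$, $9$, $30$ the dual Coxeter number. For $k\in\frac12+\Z$, $k>h^\vee-3$, the quaternionic discrete series $D_k$ has minimal $K_\infty$-type $\mathrm{Sym}^{2k}\otimes 1$ and parameter
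$$
\Lambda=\rho+(k-h^\vee+2)\beta .
$$
There is one non-compact simple root $\alpha$, and $\langle\Lambda,\alpha^\vee\rangle=k-h^\vee+3$. So all the $D_k$ except the first are strongly regular. Let $S_k(K)=\Hom(D_k,L^2(G(\Q)\ba\Gt(\A)))^K$; the corresponding forms are cuspidal \cite{Wa}.

\vspace{2mm}

\noindent\textbf{Corollary.} \textit{Assume $k\ge5/2$, $15/2$, $57/2$ respectively. For every level $K$, every Hecke operator with rational values has a rational characteristic polynomial on $S_k(K)$. The Galois conjugates of a system of eigenvalues in $S_k(K)$ occur in $S_k(K)$ with the same multiplicity.}

\subsection{}
We return to an arbitrary $G$. The \textit{character} of a local packet is the sum of the characters of its members. It determines the packet. The packet of $\pi_f$ is the family of the packets of the $\pi_p$. The group $\Aut(\C)$ acts on packets.

\begin{theorem}\label{main2}
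Assume $D$ strongly regular and $m(D\otimes\pi_f)>0$.

(i) For $\sigma\in\Aut(\C/F_0)$, there is $\pi'_f$ having the same packet as $\sigma(\pi_f)$, with $m(D\otimes\pi'_f)>0$.

(ii) There is a number field containing, for all $p$, the values of the character of the packet of $\pi_p$ on the functions with rational values.

(iii) The field of rationality of each $\pi_p$ is a number field. Every Hecke operator with rational values has algebraic eigenvalues on $\pi_f$.
\end{theorem}

Say that $\pi'_f$ \textit{occurs} if $m(D\otimes\pi'_f)>0$. Fix a level $K$ with $\pi_f^K\neq0$. Let $\mathcal P$ be the set of packets $\omega=(\omega_p)$ of representations which occur, and such that each $\omega_p$ has a member with $K_p$-fixed vectors.

We claim that $\mathcal P$ is finite. Let $U\subset G_{\ad}(\A_f)$ be a compact open subgroup normalising the lifted group $K$. Put $G_{\ad}(\Q)^+=G_{\ad}(\Q)\cap G_{\ad}(\R)^0$, and let $g_1,\dots,g_s$ represent $G_{\ad}(\Q)^+\ba G_{\ad}(\A_f)/U$. If $\pi'_f$ occurs and has its packet in $\mathcal P$, it has a vector fixed by $gKg^{-1}$ for some $g\in G_{\ad}(\A_f)$. The group $G_{\ad}(\Q)^+$ preserves the discrete spectrum, and acts on $\Gt_\infty$ by inner automorphisms. So a conjugate of $\pi'_f$ occurs and has a vector fixed by one of the $g_iKg_i^{-1}$. The claim follows from Lemma \ref{gap}.

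Let $\ell$ be odd and split, with $K_\ell=G(\Z_\ell)$. Let $\omega\in\mathcal P$ be the packet of a representation $\pi'_f$ which occurs. By Lemma \ref{isol}, $e\ge0$, so $\bar e(\pi'_f)>0$. The function $\bar e$ is invariant under $G_{\ad}(\Q_\ell)$, and $\pi'_\ell$ is conjugate to a spherical representation. Proposition \ref{key} thus gives $\bar e(\sigma(\pi'_f))>0$ for $\sigma\in\Aut(\C/\Q^{(\ell)})$. Hence $\mathcal P$ is stable under this group.

Choose functions $h_p$ with rational values at finitely many primes. Let $t(\omega)$ be the sum of the values of the characters of the $\omega_p$ on the $h_p$. The polynomial
$$
\prod_{\omega\in\mathcal P}(x-t(\omega))
$$
has its coefficients in $\Q^{(\ell)}$ for all the above $\ell$, hence in $F_0$ by (\ref{cheb}). For $\sigma\in\Aut(\C/F_0)$, $t$ therefore takes the same values on $\mathcal P$ and on $\sigma(\mathcal P)$. We can choose the $h_p$ so that $t$ is injective on the finite set $\mathcal P\cup\sigma(\mathcal P)$. So $\sigma(\mathcal P)=\mathcal P$, which is (i).

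The stabiliser of the packet of $\pi_f$ now has finite index in $\Aut(\C/F_0)$, which gives (ii). Since a local packet is finite, each $\pi_p$ has a finite orbit. Its character is therefore rational over a number field. The traces of all the powers of a Hecke operator with rational values are then algebraic, which gives (iii).

\subsection{}
Finally, the same formula bounds the denominators of the eigenvalues.

\begin{theorem}
Assume $D$ strongly regular and $m(D\otimes\pi_f)>0$. Let $\ell$ be an odd prime at which $G$ is split and $\pi_\ell$ is spherical. Let $K^\ell$ be a level away from $\ell$, given volume $1$, and let $h$ be a $K^\ell$-bi-invariant Hecke operator away from $\ell$, with values in $\Z$. Then the eigenvalues of $h$ on $\pi^\ell$ are integral at all the places above $\ell$.
\end{theorem}

Fix an embedding $\overline\Q\to\overline\Q_\ell$ and a contracting element $z$. Give $K=IK^\ell$ the volume $1$. For $h'$ with values in $\Z$, of level $K^\ell$, the product of the volume and the orbital integral in (\ref{tf}) is
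$$
\sum_{y\in T(\Q)\ba G(\A_f)/K}\frac{(h_z\otimes h')(y^{-1}\gamma_fy)}{|T(\Q)\cap yKy^{-1}|}.
$$
The denominators are orders of finite subgroups of $G(\Q)$, so they are bounded. By (a) of \S~3.1, the $\ell$-adic absolute values of the numbers $\chi(\gamma)$ and $1-\alpha(\gamma)$ are those of a Weyl conjugate of $z$. By Lemma \ref{char}, $\Theta_D(\gamma_\infty^{-1})$ is bounded in terms of $z$ alone. Hence $\mathcal T(h_z\otimes h')$ is $\ell$-adically bounded, uniformly in $h'$.

The multiplicities are non-negative and $(\pi_{\ell,N_0})^{T_1}\ne0$. As in the proof of Lemma \ref{sep}, we can therefore choose $z$ so that
$$
b=\sum_{\pi'_\ell}m(D\otimes\pi'_\ell\otimes\pi^\ell)\tr\pi'_\ell(h_z)\neq0 .
$$
By Theorem \ref{main2}, the finitely many Hecke modules occurring at level $K$ are defined over $\overline\Q$. So there is an operator $h_0$ of level $K^\ell$, with algebraic values, which is the identity on $(\pi^\ell)^{K^\ell}$ and is zero on the other modules away from $\ell$. Then
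$$
b\,\tr\pi^\ell(h^n)=\mathcal T\big(h_z\otimes(h_0*h^n)\big)
$$
is $\ell$-adically bounded as $n$ varies. The rational function $\sum_n\tr\pi^\ell(h^n)x^n$ thus has no pole in the open unit disc. Its poles are the inverses of the non-zero eigenvalues of $h$, which are therefore integral.

\end{document}
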